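\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage[utf8]{inputenc}
\usepackage{times}
\usepackage[T1]{fontenc}
\def\C{{\mathbb C}}
\def\D{{\mathbb D}}
\def\F{{\mathbb F}}
\def\K{{\mathbb K}}
\def\R{{\mathbb R}}
\def\S{{\mathbb S}}
\def\Z{{\mathbb Z}}
\def\ol{\overline}
\def\map{\colon}
\def\del{\partial}
\def\id{\mathrm{id}}
\def\Step#1){\medskip\noindent\hbox to \parindent{#1)\hfill}}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem*{acknowledgments}{Acknowledgments}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\MT}{MT}
\DeclareMathOperator{\SH}{SH}
\DeclareMathOperator{\Int}{Int}

\begin{document}

\title{SMALL EXOTIC CONTACT SPACES\\ A view from the mapping torus}
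\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

This paper is about the open subsets of the standard contact space $\R^{2n+1}$
which are diffeomorphic to $\R^{2n+1}$. We prove that they need not be standard,
by means of an ideal Liouville domain attached to a contracting map. By a
\emph{domain} we mean a compact manifold with boundary. Contact structures are
cooriented, and contact embeddings have codimension~$0$ and respect
coorientations.

\begin{definition}[Small Exotic Spaces]
A \emph{small exotic space} is an open subset of the standard contact space
$\R^{2n+1}$ which is diffeomorphic, but not contactomorphic, to the whole space.
\end{definition}

There is no such set in dimension $3$, where Eliashberg proved that $\R^3$ has
only one tight contact structure \cite{El1}. In all dimensions, the open sets
which are starshaped for the contact dilation are standard \cite{CKS, El2}. If no
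embedding is required, exotic tight structures do exist: Fauteux-Chapleau and
Helfer found a countable infinity of them in every odd dimension at least $5$, by
computing a contact homology for punctured Brieskorn spheres \cite{FH}. Whether an
exotic structure can sit \emph{inside} the standard one is a problem posed by
Eliashberg, for $n>2$, in \cite[Section 2]{El2}. He asks for any small exotic
space, and more precisely for one which is the interior of a smooth closed ball
with \emph{convex} boundary (that is, transverse to a contact vector field). We
answer both questions.

\begin{theorem}[Exotic Balls] \label{t:ball}
For every $n \ge 2$, the standard contact space $\R^{2n+1}$ contains a smooth
closed ball with convex boundary whose interior is a small exotic space. For
$n \ge 5$, it contains infinitely many such balls with pairwise
non-contactomorphic interiors.
\end{theorem}

\begin{theorem}[A Continuum of Small Exotic Spaces] \label{t:cont}
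For every $n \ge 5$, the standard contact space $\R^{2n+1}$ contains a continuum
of pairwise non-contactomorphic small exotic spaces.
\end{theorem}

Both statements remain true if contactomorphisms may reverse coorientations,
since the standard space has such an automorphism and classes merge at most in
pairs.

The balls of Theorem \ref{t:ball} are familiar objects: They are thickenings of
exotic Weinstein balls. The difficulty is that their exotic features are visible
on the boundary only. Their interiors carry contact forms without closed Reeb
orbits, and a contactomorphism between interiors has no reason to extend. In the
symplectic setting, Courte showed that the boundary can indeed be lost in this way
\cite{Co}.

We get around this with the idea behind Giroux's ideal Liouville domains
\cite{Gi}: Adding a boundary at infinity, along which the Liouville form has a
simple pole, turns an open symplectic manifold into a compact object which is
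stable under deformation. The symplectization of an open contact manifold has no
compactification of this kind. However, its quotient by a contracting contact
embedding has one. Two contracting flows on the same manifold can be connected
through contractions, so stability gives an invariant of the open manifold. For
the contactization $C(E) = (\Int E \times \R, \lambda+dz)$ of an ideal Liouville
domain $E$, the outcome is:

\begin{theorem}[What a Contactization Remembers] \label{t:cancel}
Let $E$ and $E'$ be ideal Liouville domains. If $C(E)$ and $C(E')$ are
contactomorphic, then the ideal Liouville domains $E \times T^*\S^1$ and
$E' \times T^*\S^1$ are isomorphic.
\end{theorem}

The first part of the paper sets up the mapping tori and proves Theorem
\ref{t:cancel}, with no holomorphic curves. The second part applies symplectic
cohomology to them and proves Theorems \ref{t:ball} and \ref{t:cont}.

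\begin{acknowledgments}
Several ideas below come from elsewhere. That a contact contraction gives a
Liouville domain is due to Huang \cite{Hu}. Comparing two structures through
mapping tori goes back to Mather's trick in topology \cite{Ma}. Contractible
Weinstein domains with non-trivial Floer theory were discovered by Seidel and
Smith \cite{SS, Se}. Telling Weinstein manifolds apart with prime numbers is an
idea of Abouzaid and Seidel \cite{AS}, which we use in the form given by Lazarev
and Sylvan \cite{LS}. The deformation in Proposition \ref{p:vanish} is close to
Avdek's handle attachments \cite{Av} and to the folds used in \cite{BC}.
\end{acknowledgments}

\subsection{Contractions and their mapping tori}

Recall that an \emph{ideal Liouville domain} is a domain $E$ whose interior has a
symplectic form with a primitive $\lambda$ of the following kind: If $u$ is a
defining function for $\del E$, then $u\lambda$ extends smoothly over $E$ and
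restricts to a contact form on $\del E$. Such a primitive is an \emph{ideal
Liouville form}. We need four facts from \cite{Gi}.
\begin{itemize}
\item
\emph{Completion} (Proposition 4 and Example 10). The vector field $Z$ dual to
$\lambda$ is complete, and $E$ is recovered from $(\Int E,\lambda)$ by adding the
space of trajectories which escape to infinity. Every ordinary Liouville domain
has an ideal completion, which we denote by the same letter.
\item
\emph{Stability} (Lemma 7). Along a smooth path of ideal Liouville structures,
all structures are related by an isotopy of the domain.
\item
\emph{Exact isotopies} (Corollary 6). After a symplectic isotopy, any path of
ideal Liouville forms reads $\lambda + df_t$, where the functions $f_t$ have
compact support in $\Int E$.
\item
\emph{Products} (Proposition 11). A product of interiors, with the sum of the
Liouville forms, is the interior of a canonical ideal Liouville domain.
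\end{itemize}

\begin{definition}[Contractions]
A \emph{contraction} of a contact domain $N$ is a contact embedding $f \map N \to
\Int N$ such that $f^*\alpha < \alpha$ for some contact form $\alpha$. This means
that $f^*\alpha = e^{-h}\alpha$ with $h>0$. The \emph{attractor} of $f$ is the
compact invariant set $A := \bigcap_k f^k(N)$.
\end{definition}

Let $\ol{SN}$ be the symplectization of $N$ with a copy of $N$ added at positive
infinity. The form $\alpha$ identifies $\ol{SN}$ with $N \times \R_{\ge0}$, the
Liouville form being $\alpha/u$. The contraction has a canonical lift which
preserves this form, namely
$$ \bar f(x,u) = \bigl(f(x), e^{-h(x)}u\bigr). $$
We remove the attractor from the boundary at infinity and define the
\emph{mapping torus} of $f$ as the orbit space
$$ \MT(f) := X \big/ \bigl(p \sim \bar f(p)\bigr), \quad \text{where} \quad
   X := (\Int N \times \R_{\ge0}) - (A \times \{0\}). $$

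\begin{proposition}[The Mapping Torus] \label{p:mt}
The space $\MT(f)$ is an ideal Liouville domain, and $\alpha/u$ descends to an
ideal Liouville form on it.
\end{proposition}

\begin{proof}
Since $f$ is injective, $f^{-1}(A) = A$, and so $\bar f$ is an open embedding of
$X$ into itself. Set $O := \Int N \times [0,1)$ and $Q_k := \bar f^k(N \times
[0,1])$. Then $Q_{k+1} \subset \bar f^k(O) \subset Q_k$, and the intersection of
the compact sets $Q_k$ is $A \times \{0\}$.

A compact set $K \subset X$ misses some $Q_m$, while $\bar f^k(K) \subset Q_m$ for
all large $k$. Hence $\bar f$ has no periodic point in $X$, and $\bar f^k(K)$ meets
$K$ for finitely many $k$ only. The orbit space is therefore a Hausdorff manifold
with boundary, and the projection is a local diffeomorphism.

Every orbit enters $Q_1$. If $p$ is a point of the orbit in $Q_1$, and $k$ is the
largest integer such that $p \in Q_k$, then $\bar f^{1-k}(p)$ lies in $Q_1 - Q_2$.
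So every orbit meets the compact subset $Q_1 - \bar f^2(O)$ of $X$, and $\MT(f)$ is
compact. Finally, $u$ is a local defining function for the boundary, and
$u \cdot (\alpha/u) = \alpha$ is smooth and induces a contact form there.
\end{proof}

\begin{lemma}[Invariance] \label{l:inv}
Let $N$ be a contact domain with a contact form $\alpha$.
\begin{itemize}
\item[\textup{a)}]
Let $f$ be a contraction of $N$, and $N_0 \subset N$ a domain whose interior
contains $f(N_0)$ and the attractor of $f$. Then $f$ and its restriction to $N_0$
have the same mapping torus.
\item[\textup{b)}]
If $f_t$ $(t \in [0,1])$ is a piecewise smooth path of contractions with
$f_t^*\alpha < \alpha$, then $\MT(f_0)$ and $\MT(f_1)$ are isomorphic.
\end{itemize}
\end{lemma}

\begin{proof}
In a), the two maps have the same attractor, and every orbit of $\bar f$ ends up
in $\Int N_0 \times \R_{\ge0}$.

For b), we may assume that the path is smooth. The previous proof applies to the
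map $(t,p) \mapsto (t,\bar f_t(p))$. It gives a compact manifold with a submersion
to $[0,1]$, which is also a submersion on $\{u=0\}$ and whose fibers are the
domains $\MT(f_t)$. A trivialization of this bundle produces a smooth path of ideal
Liouville structures on one domain, and we conclude by stability.
\end{proof}

\begin{example}[Contactizations and Handlebodies] \label{x:handle}
Let $E$ be an ideal Liouville domain with a form $\lambda$. We write $\phi_t$ for
the flow of $Z$, and $\Sigma$ for the \emph{skeleton}, the compact set of points
which do not escape to infinity. The contactization $C(E)$ has the contact form
$\alpha := \lambda + dz$. It does not depend on $\lambda$ up to contactomorphism,
because the map $(y,z) \mapsto (y, z-f(y))$ pulls $\alpha + df$ back to $\alpha$.
The standard space $\R^{2n+1}$ is the contactization of the standard ball
$\D^{2n}$.

The \emph{dilation flow} $\delta_t(y,z) := (\phi_{-t}(y), e^{-t}z)$ satisfies
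$\delta_t^*\alpha = e^{-t}\alpha$. As $t \to +\infty$, it pushes every compact set
into any given neighborhood of $\Sigma \times \{0\}$. We identify the latter set
with $\Sigma$.

Choose a proper function $\rho \map \Int E \to \R_{\ge0}$ which vanishes near
$\Sigma$ and satisfies $Z \cdot \rho > 0$ wherever $\rho>0$. We call the domains
$$ H := \{\rho(y) + z^2 \le c\} \subset C(E), \quad c>0, $$
\emph{handlebodies}. Each of them is diffeomorphic to $E \times [-1,1]$ with
rounded corners. The dilation flow enters $H$ transversely. So $\del H$ is convex
and, for every $\tau>0$, the map $\delta_\tau$ is a contraction of $H$ with
attractor $\Sigma$.
\end{example}

\begin{proposition}[The Mapping Torus of a Dilation] \label{p:dil}
For every handlebody $H \subset C(E)$ and every $\tau>0$, the mapping torus of
$\delta_\tau \map H \to H$ is isomorphic to $E \times T^*\S^1$.
\end{proposition}

\begin{proof}
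Put $u = e^{-q}$. The interior of the mapping torus is the quotient of
$(C(E) \times \R, e^q\alpha)$ by the map $(x,q) \mapsto (\delta_\tau(x), q+\tau)$.
We use the coordinates
\begin{equation} \label{e:coord}
v := \phi_q(y), \qquad p := -e^q z, \qquad q.
\end{equation}
The map becomes $(v,p,q) \mapsto (v,p,q+\tau)$. Since $\lambda(Z)=0$, we have
$v^*\lambda = e^q\lambda$. Since also $e^q dz = p\,dq - dp$, the Liouville form
becomes
$$ \lambda + p\,dq - dp \quad \text{on} \quad \Int E \times T^*(\R/\tau\Z). $$
For $s \in [0,1]$, the Liouville field of $\lambda + p\,dq - s\,dp$ is
$Z + p\,\del_p + s\,\del_q$. It exits transversely from the domain
$\{\rho(v) + p^2 \le 1\}$, and all its trajectories enter this domain in backward
time. The ideal completion of the domain is thus the mapping torus for $s=1$, and
$E \times T^*\S^1$ for $s=0$. They are isomorphic by stability.
\end{proof}

We now prove Theorem \ref{t:cancel}, in a form which also covers the interiors of
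handlebodies.

\begin{proposition}[Comparing Two Dilations] \label{p:compare}
Let $U$ be either $C(E)$ or the interior of a handlebody in $C(E)$. Let $U'$ be
related in the same way to $E'$. If $U$ and $U'$ are contactomorphic, then
$E \times T^*\S^1$ and $E' \times T^*\S^1$ are isomorphic.
\end{proposition}

\begin{proof}
Identify $U$ with $U'$. This manifold now has two contact forms $\alpha,\alpha'$,
two flows $\delta_t,\delta'_t$ defined for $t \ge 0$, and two exhaustions by
handlebodies. Choose a handlebody $H$ of the first kind whose interior contains the
skeleton $\Sigma'$, and a handlebody $H' \supset H$ of the second kind. Take $M$
such that $\alpha \le M\alpha'$ and $\alpha' \le M\alpha$ on $H'$. Then take $\tau$
so large that $e^\tau > M^2$ and that $\delta_\tau(H')$ and $\delta'_\tau(H')$ lie
in $\Int H$.

Consider the restrictions to $H$ of the maps
$$ \delta_a \circ \delta'_b, \qquad a,b \in [0,\tau], \quad \max(a,b) = \tau. $$
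They send $H$ into $\Int H$. For $a=\tau$, this holds because $\delta'_b(H) \subset
H'$. For $b=\tau$, it holds because $\delta_a$ preserves $\Int H$. Moreover, on $H$,
$$ (\delta_a \circ \delta'_b)^*\alpha = e^{-a} (\delta'_b)^*\alpha
   \le M e^{-a-b} \alpha' \le M^2 e^{-\tau} \alpha < \alpha. $$
These maps therefore form a path of contractions of $H$ from $\delta_\tau$ to
$\delta'_\tau$. By Lemma \ref{l:inv}\,b), its endpoints have isomorphic mapping
tori. By Lemma \ref{l:inv}\,a), the mapping torus of $\delta'_\tau$ is the same on
$H$ and on $H'$. Proposition \ref{p:dil} completes the proof.
\end{proof}

\subsection{Mapping tori in the standard contact space}

We write $\SH(E;\K)$ for the symplectic cohomology of $E$ over a field $\K$. It is
an invariant of the ideal completion, and it vanishes for $\D^{2n}$. Weinstein
structures are taken to be generic, so that their Lagrangian cocores are properly
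embedded. The following results will be used.
\begin{itemize}
\item[(V)]
If a Liouville subdomain of $E$ has non-zero symplectic cohomology, so does $E$.
If no Reeb orbit on the boundary of a Liouville domain $E$ is contractible in $E$,
then $\SH(E;\K)$ contains $H^*(E;\K)$, and so is non-zero \cite{Vi, Se}.
\item[(O)]
$\SH(E \times T^*\S^1;\K) \cong \SH(E;\K) \otimes \SH(T^*\S^1;\K)$ \cite{Oa}. In
particular, this space vanishes if and only if $\SH(E;\K)$ does.
\item[(G)]
For a Weinstein domain, three conditions are equivalent: Symplectic cohomology
vanishes; the wrapped Fukaya category vanishes; all Lagrangian cocores are zero
objects in this category \cite{CDGG, GPS2}. We apply this only to domains homotopy
equivalent to a point or a circle, for which there is no ambiguity about sign
conventions.
\item[(LS)]
Let $E$ be a Weinstein domain of dimension at least $10$, and $\ell$ a prime. After
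a Weinstein homotopy, $E$ has a sublevel set $E_\ell$ with smoothly trivial
complementary cobordism and with the following properties. The wrapped Fukaya
category of $E_\ell$ over $\F_\ell$ vanishes. Over $\F_{\ell'}$, for any other prime
$\ell'$, it is derived equivalent to that of $E$ \cite{LS}.
\item[(CE)]
Consider a subcritical Weinstein cobordism of dimension $2m \ge 6$. Every Morse
homotopy of its Lyapunov function which is fixed near the boundary and has no
critical points of index greater than $m$ underlies a Weinstein homotopy, fixed
near the negative boundary and fixed up to scaling near the positive one. If the
cobordism is diffeomorphic to a product, it is Weinstein homotopic to one without
critical points \cite[Section 14.1]{CE}.
\end{itemize}

The next lemma is essentially known \cite{SS, Se}. We include a construction
because we need all fields at once, and a smooth ball in dimension $5$.

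\begin{lemma}[Exotic Weinstein Domains] \label{l:seed}
For every $n \ge 2$, there is a contractible Weinstein domain $E$ of dimension $2n$
such that $E \times [-1,1]$ is a smooth ball and $\SH(E;\K) \ne 0$ for every
field~$\K$.
\end{lemma}

\begin{proof}
Let $S := \{z_2^2 - z_1^3 = 1\} \subset \C^2$, a punctured torus. Sixth roots of
unity act freely on $S \times \C^*$ by $(z_1,z_2,w) \mapsto (\zeta^2z_1, \zeta^3z_2,
\zeta^{-1}w)$. They preserve the strictly plurisubharmonic function $|z_1|^2 +
|z_2|^2 + (\log|w|)^2$, whose critical set is compact. A large sublevel set in the
quotient is a Stein domain $E_0$, hence a Weinstein domain after perturbation. Its
completion is $(S \times T^*\S^1)/\Z_6$. Since $S$ is the Milnor fiber of the
trefoil knot, and $\Z_6$ acts on it by the monodromy, $E_0$ is diffeomorphic to the
product of the trefoil exterior with an interval.

Let $\rho$ be as in Example \ref{x:handle} on $S$, depending only on the radial
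coordinate of the cylindrical end. Consider a closed characteristic of the invariant
hypersurface $\{\rho + p^2 = 1\} \subset S \times T^*\S^1$. If $\rho>0$ on it, it
winds around the end of $S$. Otherwise $p \ne 0$, and it winds around $\S^1$. In
both cases it is not contractible. The same then holds in the quotient, and
$\SH(E_0;\K) \ne 0$ by (V).

For $n=2$, let $E$ be obtained from $E_0$ by attaching a Weinstein $2$-handle along
a Legendrian knot homotopic to the meridian of the trefoil. By (V), $\SH(E;\K) \ne
0$. The $5$-manifold $E \times [-1,1]$ has one $0$-handle, two $1$-handles and two
$2$-handles, with presentation $\langle a,b \mid aba=bab,\ a\rangle$. Homotopic
loops in a $4$-manifold are isotopic. So the last $2$-handle cancels the $1$-handle
$a$, and then the other one cancels $b$. Thus $E \times [-1,1]$ is a ball.

To pass from $n$ to $n+1$, multiply by $T^*\S^1$ and attach a Weinstein $2$-handle
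which kills the circle. The result is contractible, and its symplectic cohomology is
non-zero by (O) and (V). Being a Weinstein domain of dimension at least $6$, it has
a simply connected boundary, so it is a ball by the $h$-cobordism theorem.
\end{proof}

Given $E$, let $Y_E$ be the ideal boundary of the product $E \times \D^2$. It is the
space of escaping trajectories in $\Int E \times \C$, for the form $\lambda +
\frac12(a\,db - b\,da)$, where $w = a+ib$. The maps $(y,z) \mapsto (y,\pm(1+2iz))$
pull this form back to $\alpha$. They induce contact embeddings
$$ j_\pm \map C(E) \to Y_E, $$
whose images are the \emph{hemispheres} $\{\pm a>0\}$.

\begin{lemma}[Hemispheres] \label{l:hemi}
If $E$ is a contractible Weinstein domain of dimension $2n \ge 4$, then $Y_E$ is
contactomorphic to the standard sphere $\S^{2n+1}$.
\end{lemma}

\begin{proof}
The domain $E \times \D^2$ is contractible and subcritical, of dimension at least
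$6$, and its boundary is simply connected. The complement of a small ball around
the minimum is therefore a smooth product, and (CE) applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:ball}]
Take $E$ as in Lemma \ref{l:seed}, and a handlebody $H \subset C(E)$. It is a smooth
ball with convex boundary. By Lemma \ref{l:hemi}, it embeds in the complement of a
point in $\S^{2n+1}$, which is the standard $\R^{2n+1}$. If $\Int H$ were
contactomorphic to $\R^{2n+1} = C(\D^{2n})$, Proposition \ref{p:compare} would give
an isomorphism between $E \times T^*\S^1$ and $\D^{2n} \times T^*\S^1$. By (O), the
symplectic cohomology of the former is non-zero and that of the latter is zero. So
$\Int H$ is a small exotic space.

For $n \ge 5$, apply the same construction to the balls $E_\ell$ of (LS). By (G) and
(O), $\SH(E_\ell \times T^*\S^1; \F_{\ell'})$ vanishes exactly when $\ell' = \ell$.
By Proposition \ref{p:compare}, the interiors of their handlebodies are exotic and
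pairwise non-contactomorphic.
\end{proof}

\begin{remark}[Stabilization]
The proof of Lemma \ref{l:hemi} shows that $E \times \D^2$ is isomorphic to
$\D^{2n+2}$. So the small exotic space $C(E)$ becomes standard after multiplication
by the Liouville plane, much as the Whitehead manifold becomes Euclidean after
multiplication by a line.
\end{remark}

The spaces of Theorem \ref{t:cont} are increasing unions of handlebodies, in which
one more prime is inverted at each step. To distinguish them, we need to control
the mapping tori of contractions other than dilations.

\begin{proposition}[Vanishing for Mapping Tori] \label{p:vanish}
Let $E$ be a contractible Weinstein domain with $\SH(E;\K) = 0$, and $H \subset
C(E)$ a handlebody. Let $f$ be a contact embedding of a neighborhood of $H$ into
$\Int H$ such that $f^*\alpha < \alpha$, where $\alpha = \lambda+dz$. Then
$\SH(\MT(f);\K) = 0$.
\end{proposition}

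\begin{proof}
By Lemma \ref{l:inv}\,b), we may replace $f$ by $g := \delta_\tau \circ f$, with
$\tau = 10$. We will make $\MT(g)$ Weinstein and locate its cocores.

\Step1)
\emph{A domain with a neck.} Write $f^*\alpha = e^{-h}\alpha$. In the coordinate
$q = -\log u$, the lift of $g$ is $(x,q) \mapsto (g(x), q+\tau+h(x))$. Choose a
function $\sigma$ with $\sigma'>0$ and $\sigma(q) = q$ for $q \ge 0$, which is very
close to $0$ for $q \le 0$ and has a very small derivative there, except near $q=0$.
Set
$$ R := \{ (x,q) : x \in \delta_{\sigma(q)}(H), \ -h(x) \le q \le \tau \}. $$
The lift of $g$ sends the bottom face $\{q=-h(x)\}$ into the interior of the top face
$\{q=\tau\}$, and it makes no other identification in $R$. The Liouville field
$\del_q$ exits transversely through the side face and through the remaining part of
the top face. After gluing and rounding corners, we get a Liouville domain $V
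\subset \Int \MT(g)$. Every trajectory enters $V$ in backward time, so $\MT(g)$ is
the ideal completion of $V$.

Write $H = \{\rho+z^2 \le c\}$. In the coordinates \eqref{e:coord}, the part of $V$
where $1 \le q \le \tau-1$ is a product \emph{neck}
$$ \{\rho(v) + p^2 \le c\} \times [1,\tau-1], \quad \text{with the form} \quad
   \lambda + p\,dq - dp. $$

\Step2)
\emph{Stopping the flow.} Let $\beta(q)$ be a function equal to $1$ near the ends of
the neck, with $|\beta'|<1$. In the neck, we replace the form by $\lambda + p\,dq -
d(\beta p)$. Its Liouville field is
$$ Z + (1-\beta')\,p\,\del_p + \beta\,\del_q, $$
which still exits through $\del V$. The admissible functions $\beta$ form a convex
set containing $1$, so all these Liouville structures on $V$ are homotopic.

Choose $\beta$ with exactly two zeros $q_0<q_1$, both simple. The zeros of the
Liouville field are the points $(v_0,0,q_i)$, where $v_0$ is a zero of $Z$. If
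$\varphi$ is the Lyapunov function of $E$, they have the local Morse Lyapunov
functions
$$ \varphi + p^2 - (q-q_0)^2 \quad \text{and} \quad \varphi + p^2 + (q-q_1)^2. $$
In backward time, a trajectory either stays in the slice $\{q=q_0\}$, or tends to the
slice $\{q=q_1\}$ after passing at most once through the gluing region. In both cases
it converges to a zero. A trajectory between zeros either goes from $\{q=q_1\}$ to
$\{q=q_0\}$, or stays in one of these slices and increases $\varphi$. So there is no
broken loop. These three properties (local Morse Lyapunov functions, backward
convergence, no broken loop) imply that $V$ is a Weinstein domain
\cite[Section 2.2]{BC}.

\Step3)
\emph{The cocores.} The Lagrangian cocores of $V$ are the products of the Lagrangian
cocores $D$ of $E$ with the cotangent fiber over $q_0$. Deform $\beta$ linearly to
an admissible function which vanishes on a whole interval $I$ around $q_0$. The
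Liouville form vanishes on these products throughout the deformation, so their
wrapped Floer cohomology does not change. At the end, the completion of $V$ contains
the Liouville sector $\Int E \times T^*I$. Our Lagrangians are then the images of the
cocores $D$ under the stabilization functor \cite{GPS2} followed by the functor of
this inclusion of sectors \cite{GPS1}. By (G), each $D$ is a zero object, hence so is
its image. Applying (G) to $V$, we get $\SH(V;\K)=0$.
\end{proof}

We next fit the handlebodies together inside the sphere. Let $E$ be a contractible
Weinstein domain and $N \subset C(E)$ a domain. We say that a contact embedding
$e \map N \to \S^{2n+1}$ is \emph{polar} if it is the restriction of $\chi \circ j_+$
for some contactomorphism $\chi \map Y_E \to \S^{2n+1}$. By isotopy extension, a
contact embedding isotopic to a polar one is polar.

This notion is invariant under homotopies of $E$. Indeed, a homotopy can be written
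$\lambda + df_t$, with compact supports, and Example \ref{x:handle} identifies the
contactizations. If $\rho$ vanishes on the supports, all the ideal boundaries are
identified with the hypersurface $\{\rho + |w|^2 = 1\}$. By Gray's theorem, the maps
$j_+$ then form an isotopy of contact embeddings in a fixed contact manifold.

\begin{lemma}[Nesting] \label{l:nest}
Let $E$ be a Weinstein ball of dimension $2n \ge 6$. Suppose that, after a Weinstein
homotopy, it has a sublevel set $E'$ which is also a ball, with skeleton $\Sigma'$.
For every polar embedding $e$ of a handlebody $H \subset C(E)$, there is a polar
embedding $e'$ of a handlebody $H' \subset C(E')$ such that
$$ e'(\Sigma') \subset \Int e(H) \quad \text{and} \quad e(H) \subset \Int e'(H'). $$
\end{lemma}

\begin{proof}
For $\tau>0$, the map $e \circ \delta_\tau$ is a polar embedding of $N :=
\delta_{-\tau}(H)$ with the same image as $e$. For large $\tau$, the interior of $N$
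contains the skeleton of the deformed Weinstein structure. So we may work with that
structure. We then have $E' = \{\varphi \le c'\}$ and $C(E') \subset C(E)$, the
domain $N$ contains $\Sigma'$ in its interior, and the given image is
$\chi(j_+(N))$. We write $j'_\pm$ for the hemispheres of $Y_{E'}$.

\Step1)
\emph{There is a contactomorphism $\psi \map Y_{E'} \to Y_E$ such that $\psi \circ
j'_\pm = j_\pm$ near $\Sigma'$.} For $c$ larger than all critical values, the set
$$ W := \{c' \le \varphi + |w|^2 \le c\} \subset \Int E \times \C $$
is a Weinstein cobordism from $Y_{E'}$ to $Y_E$, of dimension $2n+2$, with critical
points of index at most $n$. Their stable manifolds lie in $\{w=0\}$, so they miss
$K_0 := j'_+(\Sigma') \cup j'_-(\Sigma')$. Near $K_0$, the holonomy of the Liouville
flow takes $j'_\pm$ to $j_\pm$. We must extend this germ.

The cobordism $W$ is a simply connected $h$-cobordism. Smale's proof removes its
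critical points through a Morse homotopy in which the indices stay at most $n$,
because trading handles of index $0$ and $1$ creates only handles of index $2$ and
$3$. By (CE), this underlies a Weinstein homotopy with Liouville fields $Z_t$. Let $B
\subset [0,1] \times Y_{E'}$ be the compact set of pairs $(t,x)$ such that the
$Z_t$-trajectory of $x$ does not reach $Y_E$. It is a countable union of submanifolds
of dimension at most $n$, and the same is true of $K_0$.

Choose a family $\gamma_s$ of contactomorphisms of $Y_{E'}$, indexed by a ball in some
$\R^m$, such that $\gamma_0 = \id$ and every map $s \mapsto \gamma_s(x)$ is a
submersion. The triples $(s,t,x)$ with $t>0$, $x \in K_0$ and $(t,\gamma_{ts}(x)) \in
B$ form a countable union of manifolds of dimension at most
$$ (m+1+n) - (n+2) = m-1. $$
So, for a generic $s$, there is no such triple. Composing $\gamma_{ts}$ with the
holonomy of $Z_t$, we get an isotopy of contact embeddings of a neighborhood of $K_0$
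in $Y_E$. It starts at our germ, and it ends at the restriction of a global
contactomorphism since $Z_1$ has no zeros. Isotopy extension gives $\psi$.

\Step2)
\emph{Pushing into a hemisphere.} The compact set $K := \psi^{-1}(j_+(N))$ is disjoint
from $j'_-(\Sigma')$. We claim that some contactomorphism $\theta$ of $Y_{E'}$, equal
to the identity near $j'_+(\Sigma')$, sends $K$ into the positive hemisphere.

The equator $\{a=0\}$ is convex. Indeed, let $r$ be the function, homogeneous of
degree $1$ for the Liouville flow, which equals $1$ on $\{\rho+|w|^2=1\}$. The
homogeneous Hamiltonian $b\sqrt r$ has a positive $b$-derivative, so it defines a
contact vector field transverse to the equator. After a cutoff, its flow (in the
suitable direction) sends a neighborhood $O$ of the closed positive hemisphere into
the open one. The complement of $O$ lies in $j'_-(H'')$ for some handlebody $H''
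\subset C(E')$. Consider the reversed dilation flow in the negative hemisphere, cut
off outside a neighborhood of $H''$. Since $K$ misses the skeleton, this flow pushes
$K$ out of $j'_-(H'')$, hence into $O$. The claim follows by composing the two maps.

Finally, choose $H'$ so large that $j'_+(\Int H')$ contains $\theta(K)$. The
restriction of $\chi \circ \psi \circ \theta^{-1} \circ j'_+$ to $H'$ is the required
embedding.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:cont}]
Let $P = \{\ell_1,\ell_2,\dots\}$ be an infinite set of primes. Start with the ball
$E^0$ of Lemma \ref{l:seed}, and let $E^i \subset E^{i-1}$ be given by (LS) for the
prime $\ell_i$. By (G), $\SH(E^i;\F_\ell)$ vanishes exactly when $\ell$ is one of
$\ell_1,\dots,\ell_i$. Lemmas \ref{l:hemi} and \ref{l:nest} provide handlebodies
$H_i$ of $C(E^i)$, embedded in $\S^{2n+1}$, such that
$$ \Sigma_{i+1} \subset \Int H_i \quad \text{and} \quad H_i \subset \Int H_{i+1}, $$
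where $\Sigma_i$ is the skeleton of $E^i$. Set $U_P := \bigcup_i H_i$. As an
increasing union of smooth balls, $U_P$ is diffeomorphic to $\R^{2n+1}$. It misses a
point of the sphere, so it is an open subset of the standard contact space.

Suppose that $U_P$ is contactomorphic to $U_Q$, and that some prime $\ell$ lies in $P$
but not in $Q$. Identify the two manifolds, and mark with a prime the objects
associated with $Q$. Choose $i$ and then $k$ so large that
$$ \SH(E^i;\F_\ell) = 0, \qquad H'_0 \subset \Int H_i, \qquad H_i \subset \Int H'_k. $$
The dilation flow of $H'_k$ pushes this handlebody into $\Int H'_{k-1}$, that of
$H'_{k-1}$ pushes it further into $\Int H'_{k-2}$, and so on. We obtain a path
$\kappa_t$ $(t \in [0,1])$ of contact embeddings of $H'_k$ in itself, with $\kappa_0 =
\id$ and $\kappa_1(H'_k) \subset \Int H'_0$. Let $\delta'$ be the dilation flow of
$H'_k$. For large $\tau$, all the maps $\kappa_t \circ \delta'_\tau$ contract the
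contact form of $H'_k$. By Lemma \ref{l:inv}\,b) and Proposition \ref{p:dil}, the map
$g := \kappa_1 \circ \delta'_\tau$ satisfies
$$ \MT(g) \cong (E')^k \times T^*\S^1. $$
Since $\ell \notin Q$, it follows from (O) that $\SH(\MT(g);\F_\ell) \ne 0$.

On the other hand, $g$ sends $H'_k$ into $\Int H_i$. If $\tau$ is large enough, it
also contracts the contact form of $C(E^i)$ on a neighborhood of $H_i$. By Lemma
\ref{l:inv}\,a), its restriction to $H_i$ has the same mapping torus. Proposition
\ref{p:vanish} then gives $\SH(\MT(g);\F_\ell) = 0$, a contradiction.

The manifolds $U_P$ are therefore pairwise non-contactomorphic. At most one of them
is standard, and there is a continuum of infinite sets of primes.
\end{proof}

\begin{remark}[Low Dimensions]
The bound $n \ge 5$ comes only from (LS). For $n = 2,3,4$, we have shown that small
exotic spaces exist, but not that there are infinitely many.
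\end{remark}

\begin{thebibliography}{MMMM}
\frenchspacing

\bibitem[AS]{AS}
M.~\textsc{Abouzaid} and P.~\textsc{Seidel} ---
Altering symplectic manifolds by homologous recombination. \
arXiv:1007.3281.

\bibitem[Av]{Av}
R.~\textsc{Avdek} ---
Liouville hypersurfaces and connect sum cobordisms. \
\textit{J. Symplectic Geom.} \textbf{19} (2021), 865--957.

\bibitem[BC]{BC}
J.~\textsc{Breen} and A.~\textsc{Christian} ---
Torus bundle Liouville domains are stably Weinstein. \
arXiv:2109.07615.

\bibitem[CDGG]{CDGG}
B.~\textsc{Chantraine}, G.~\textsc{Dimitroglou Rizell}, P.~\textsc{Ghiggini} and
R.~\textsc{Golovko} ---
Geometric generation of the wrapped Fukaya category of Weinstein manifolds and
sectors. \
\textit{Ann. Sci. \'Ec. Norm. Sup\'er.} \textbf{57} (2024), 1--85.

\bibitem[CE]{CE}
K.~\textsc{Cieliebak} and Y.~\textsc{Eliashberg} ---
\textit{From Stein to Weinstein and Back}. \
Amer. Math. Soc. Colloq. Publ. \textbf{59}, Amer. Math. Soc. 2012.

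\bibitem[CKS]{CKS}
Y.~\textsc{Chekanov}, O.~\textsc{van Koert} and F.~\textsc{Schlenk} ---
Minimal atlases of closed contact manifolds. \
arXiv:0807.3047.

\bibitem[Co]{Co}
S.~\textsc{Courte} ---
Contact manifolds with symplectomorphic symplectizations. \
\textit{Geom. Topol.} \textbf{18} (2014), 1--15.

\bibitem[El1]{El1}
Y.~\textsc{Eliashberg} ---
Classification of contact structures on $\R^3$. \
\textit{Internat. Math. Res. Notices} (1993), 87--91.

\bibitem[El2]{El2}
Y.~\textsc{Eliashberg} ---
Weinstein manifolds revisited. \
\textit{Modern Geometry}, 59--82, Proc. Sympos. Pure Math. \textbf{99},
Amer. Math. Soc. 2018; arXiv:1707.03442.

\bibitem[FH]{FH}
F.-S.~\textsc{Fauteux-Chapleau} and J.~\textsc{Helfer} ---
Exotic tight contact structures on $\R^n$. \
arXiv:2111.07590.

\bibitem[Gi]{Gi}
E.~\textsc{Giroux} ---
Ideal Liouville domains, a cool gadget. \
\textit{J. Symplectic Geom.} \textbf{18} (2020), 769--790. (Numbering refers to the
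arXiv version of August 2017.)

\bibitem[GPS1]{GPS1}
S.~\textsc{Ganatra}, J.~\textsc{Pardon} and V.~\textsc{Shende} ---
Covariantly functorial wrapped Floer theory on Liouville sectors. \
\textit{Publ. Math. Inst. Hautes \'Etudes Sci.} \textbf{131} (2020), 73--200.

\bibitem[GPS2]{GPS2}
S.~\textsc{Ganatra}, J.~\textsc{Pardon} and V.~\textsc{Shende} ---
Sectorial descent for wrapped Fukaya categories. \
\textit{J. Amer. Math. Soc.} \textbf{37} (2024), 499--635.

\bibitem[Hu]{Hu}
Y.~\textsc{Huang} ---
A dynamical construction of Liouville domains. \
\textit{Proc. Amer. Math. Soc.} \textbf{148} (2020), 5323--5330.

\bibitem[LS]{LS}
O.~\textsc{Lazarev} and Z.~\textsc{Sylvan} ---
Prime-localized Weinstein subdomains. \
\textit{Geom. Topol.} \textbf{27} (2023), 699--737; arXiv:2009.09490.

\bibitem[Ma]{Ma}
M.~\textsc{Mather} ---
Counting homotopy types of manifolds. \
\textit{Topology} \textbf{3} (1965), 93--94.

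\bibitem[Oa]{Oa}
A.~\textsc{Oancea} ---
The K\"unneth formula in Floer homology for manifolds with restricted contact type
boundary. \
\textit{Math. Ann.} \textbf{334} (2006), 65--89.

\bibitem[Se]{Se}
P.~\textsc{Seidel} ---
A biased view of symplectic cohomology. \
\textit{Current Developments in Mathematics}, 211--253, Int. Press 2008.

\bibitem[SS]{SS}
P.~\textsc{Seidel} and I.~\textsc{Smith} ---
The symplectic topology of Ramanujam's surface. \
\textit{Comment. Math. Helv.} \textbf{80} (2005), 859--881.

\bibitem[Vi]{Vi}
C.~\textsc{Viterbo} ---
Functors and computations in Floer homology with applications, I. \
\textit{Geom. Funct. Anal.} \textbf{9} (1999), 985--1033.

\end{thebibliography}
\end{document}
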